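\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wa}{\mathbf{a}}
\newcommand{\wc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Area}{Area}

\title[A symmetry criterion for closed characteristics]
{A symmetry criterion for infinitely many closed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(n\ge2\). We prove that a centrally symmetric compact strictly
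star-shaped \(C^3\) hypersurface in \(\R^{2n}\) carries infinitely many
closed characteristics if its linear symmetries have no common invariant
complex line. More generally, let a group of symmetries have a normal
subgroup of prime order that acts freely. If there are finitely many closed
characteristics, then the whole group preserves one of them. No
nondegeneracy, convexity, or index condition is imposed. The proof combines
a Smith inequality on lens spaces with a uniform bound for the cohomology of
sublevel sets of a discrete action functional. The multiplicity problem for
general star-shaped hypersurfaces is not settled here.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let \(\Sigma\subset\R^{2n}=\C^n\) be a compact \(C^3\) hypersurface,
strictly star-shaped about the origin. Let \(H\) be the function that is
positively homogeneous of degree two and equals one on \(\Sigma\). The flow
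\(\phi^t\) of
\[
 \dot z=i\nabla H(z)
\]
preserves \(\Sigma\). Up to a constant change of speed, it restricts to the
Reeb flow of the standard Liouville form. A \emph{closed characteristic} is
the image of a periodic orbit on \(\Sigma\), so different closed
characteristics are geometrically distinct. It is conjectured that there are
always at least \(n\). For \(n\ge3\), the known results rest on convexity,
pinching, index, or nondegeneracy assumptions. Without such assumptions even
a second closed characteristic is not known to exist; see~\cite{CGG3}. We
give a criterion that involves only the symmetries of \(\Sigma\) and produces
infinitely many.

A \emph{symmetry} of \(\Sigma\) is a unitary or antiunitary map of \(\C^n\)
that preserves \(\Sigma\). Unitary symmetries commute with the flow, and
antiunitary ones reverse it. Both permute the closed characteristics. This
definition loses no generality among linear maps. The linear symplectic and
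antisymplectic maps preserving \(\Sigma\) form a compact group, and they all
become unitary or antiunitary in suitable linear symplectic coordinates.

\begin{theorem}\label{thm:main}
Let \(n\ge2\), and let \(\Sigma\subset\R^{2n}\) be a compact strictly
star-shaped \(C^3\) hypersurface. Let \(G\) be a group of symmetries of
\(\Sigma\) with a normal subgroup of prime order that acts freely on
\(\Sigma\). If \(\Sigma\) carries only finitely many closed characteristics,
then one of them is preserved by every element of \(G\).
\end{theorem}

An invariant closed characteristic gives an invariant complex line. This
leads to a condition on the representation alone.

\begin{corollary}\label{cor:line}
Let \(\Sigma\) be as in Theorem~\ref{thm:main}, and let \(G\) be a group of
symmetries of \(\Sigma\) with no invariant complex line. Assume one of the
following:
\begin{itemize}
 \item[\textup{(a)}] \(\Sigma=-\Sigma\);
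 \item[\textup{(b)}] \(G\) is a finite irreducible subgroup of \(U(n)\) with
 nontrivial center;
 \item[\textup{(c)}] \(G\) is finite and supersolvable, for instance
 nilpotent.
\end{itemize}
Then \(\Sigma\) carries infinitely many closed characteristics.
\end{corollary}

\begin{corollary}\label{cor:mechanical}
Let \(W\in C^3(\R^n)\) be even and proper, with \(q\cdot\nabla W(q)>0\) for
\(q\ne0\). Suppose that the orthogonal maps preserving \(W\) have no common
invariant line in \(\R^n\). Then \(\ddot q=-\nabla W(q)\) has infinitely many
geometrically distinct periodic solutions at every energy above \(W(0)\).
\end{corollary}

In these statements the closed characteristics may be degenerate, and their
indices and mean indices are arbitrary. Only the normal subgroup is required
to act freely, and in case \textup{(c)} no element of \(G\) need do so.
Irrational ellipsoids show that the condition on invariant lines cannot be
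dropped; see Example~\ref{ex:examples}.

Theorem~\ref{thm:main} comes from a rigidity statement that needs only the
free symmetry. Let \(g\) be a unitary symmetry of prime order \(p\) without
the eigenvalue one, for example \(g=-I\). For \(j\in\Z/p\), the solutions of
\(\phi^tz=g^jz\) are the closed orbits of period \(t\) in one free homotopy
class of the lens space \(\Sigma/\langle g\rangle\). They are critical points
of a discrete action functional on a larger lens space. In
Section~\ref{sec:prelim} we define the \emph{excess} \(b_j(t)\). It is the
dimension of the part of the mod \(p\) cohomology of a sublevel set that does
not come from the ambient lens space. It vanishes for ellipsoids.

\begin{theorem}\label{thm:excess}
Let \(\Sigma\) and \(g\) be as above, and suppose that \(\Sigma\) carries
finitely many closed characteristics. Then \(K=\sup_{t>0}b_0(t)\) is finite,
and
\[
 \int_1^\infty\sum_{j\ne0}b_j(t)\,\frac{dt}{t}\le K\log p .
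\]
Moreover, there are arbitrarily long intervals on which \(b_j\) vanishes for
every \(j\ne0\).
\end{theorem}

Rabinowitz~\cite{Rab} proved that one closed characteristic always exists.
Long and Zhu~\cite{LZ} found \(n\) on nondegenerate convex hypersurfaces, and
Liu, Long, and Zhu~\cite{LLZ} found \(n\) on centrally symmetric convex ones.
\c{C}ineli, Ginzburg, and G\"urel~\cite{CGG1} obtained \(n\) under dynamical
convexity alone. For nondegenerate hypersurfaces, convexity has been relaxed
to the exclusion of a few indices by Duan, Liu, Long, and Wang~\cite{DLLW},
and to a mean index bound by Fan and Zhao~\cite{FZ}. For smooth hypersurfaces
in \(\R^4\), Theorem~\ref{thm:main} follows from the work of
Cristofaro-Gardiner, Hryniewicz, Hutchings, and Liu~\cite{CGHHL1,CGHHL2}. In
that dimension a finite set of closed characteristics has exactly two
elements, and their periods are different.

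The closest antecedent of Theorem~\ref{thm:excess} is
\cite[Theorem~C]{CGG1}. It says that a dynamically convex flow with finitely
many closed characteristics has one-dimensional filtered symplectic homology
at every positive action. Without dynamical convexity, the dimension is known
to be bounded~\cite{CGG2}. Theorem~\ref{thm:excess} gives an analogue of
one-dimensionality in the nontrivial homotopy classes, at most actions, with
no index assumption.

Several ideas in the proof are borrowed. Homogeneous generating functions and
their cohomological indices go back to Givental~\cite{Giv} and
Th\'eret~\cite{The}, and were developed for lens spaces in~\cite{GKPS}.
Playing a Smith inequality against a uniform bound on bar lengths is
Shelukhin's approach to the Hofer--Zehnder conjecture~\cite{She}. The bound
there uses a product argument of Kislev and Shelukhin~\cite{KS}, and
Allais~\cite{All} carried out both steps with generating functions on
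projective space. Propagating an interval on which a bounded integer is
maximal is a device from~\cite{CGG1}. It is also used in~\cite{OAI}, for
closed geodesics on Riemannian spheres.

The additional step here is to keep the homotopy classes separate. A cyclic
shift of order \(p\) acts on the lens space that describes contractible
orbits of period \(pt\). Its fixed set has one component for each homotopy
class at period \(t\). Applying Smith theory to a sublevel set and to its
complement gives
\[
 b_0(pt)\ge b_0(t)+\sum_{j\ne0}b_j(t).
\]
A product argument shows that \(b_0\) is bounded when there are finitely many
closed characteristics. Hence the nontrivial classes have no excess on long
intervals. On such an interval, a second closed characteristic cannot
contribute the same cohomology at the same period as a given one. A
contributing closed characteristic therefore coincides with all its images
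under \(G\).

Section~\ref{sec:prelim} sets up the functional and its product.
Section~\ref{sec:bound} bounds \(b_0\). Section~\ref{sec:smith} contains the
Smith inequality and the proof of Theorem~\ref{thm:excess}.
Section~\ref{sec:main-proof} proves Theorem~\ref{thm:main} and its
corollaries.

\noindent\emph{Notation.}
We write \(E=\C^n\) and denote its real Euclidean product by
\(\langle\cdot,\cdot\rangle\). Cohomology has coefficients in \(\F_p\), and
\(\dim H^*\) is the total dimension. Put \(\Gamma=\langle g\rangle\) and
\(R=H^*(B\Gamma)\). The ring \(R\) is one-dimensional in each nonnegative
degree, and multiplication by a generator \(u\in R^2\) is injective. The
Euler class \(e\in R^{2n}\) of the representation \(E\) is a nonzero multiple
of \(u^n\).

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:smith}, the symmetry \(g\) is fixed
and \(\Sigma\) carries finitely many closed characteristics. A real number
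\(t\) is \emph{regular} if \(\phi^tz\ne g^jz\) for all \(z\in\Sigma\) and all
\(j\). The nonregular numbers form a discrete set containing \(0\).

\subsection{The discrete action functional}

The function \(H\) has a Lipschitz gradient on \(E\). Hence there is
\(\tau_0>0\) such that \(z\mapsto w=(z+\phi^sz)/2\) is a bi-Lipschitz
homeomorphism for \(|s|\le\tau_0\). For these \(s\), the flow has an
elementary generating function \(f_s\), positively homogeneous of degree two,
with
\begin{equation}\label{eq:generating}
 \phi^sz-z=i\nabla f_s(w),\qquad \partial_sf_s(w)=H(z),\qquad f_{-s}=-f_s;
\end{equation}
see~\cite{The,All}. The function \((s,w)\mapsto f_s(w)\) has a locally
Lipschitz derivative and is \(C^3\) where \(w\ne0\). By
\eqref{eq:generating}, \(f_s\) is invariant under every symmetry and is
nondecreasing in \(s\). There is also \(\lambda>0\) with
\(f_{\tau_0}(w)\ge\lambda|w|^2\).

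A \emph{word} is a list \(\wa=(a_1,\dots,a_N)\) with \(N\ge1\) and
\(|a_k|\le\tau_0\). Its \emph{time} is \(t(\wa)=\sum a_k\). Concatenation is
written \(\wa\wc\), and \(s^N\) is the constant word of length \(N\). For
words of equal length, \(\wa\le\wa'\) is meant componentwise. Define
\begin{align*}
 V(\wa)&=\Bigl\{(w_k,d_k)_{k=1}^N\in E^{2N}:\sum_kd_k=0\Bigr\},\\
 A_\wa&=\sum_k\bigl(f_{a_k}(w_k)+\langle w_k,id_k\rangle\bigr)+\Area(d),
 \qquad \Area(d)=\tfrac12\sum_{k<l}\langle d_l,id_k\rangle .
\end{align*}
Here \(\Area(d)\) is the symplectic area of the closed polygon with edges
\(d_k\). It is invariant under cyclic shifts and changes sign when the
polygon is reversed. It is additive when one closed polygon is inserted at a
vertex of another.

For \(j\in\Z/p\), let \(V_j(\wa)\) be the subspace of \(V(\wa^p)\) given by
\[
 (w_{k+N},d_{k+N})=(g^jw_k,g^jd_k).
\]
On \(V_j(\wa)\) we write \(A_\wa\) for the restriction of
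\(p^{-1}A_{\wa^p}\). For \(j=0\) this recovers \(V(\wa)\) and its functional.
For \(j\ne0\), the condition \(\sum d_k=0\) is automatic, because \(g^j\) has
no eigenvalue one. Thus
\begin{equation}\label{eq:dimensions}
 \dim_\C V_0(\wa)=n(2N-1),\qquad \dim_\C V_j(\wa)=2nN\quad(j\ne0).
\end{equation}
The group \(\Gamma\) acts diagonally on \(V_j(\wa)\), preserves \(A_\wa\),
and acts freely away from the origin.

\begin{lemma}\label{lem:critical}
The critical points of \(A_\wa\) on \(V_j(\wa)\) correspond to the solutions
of \(\phi^{t(\wa)}z=g^jz\) in \(E\). At a nonzero critical point all \(w_k\)
are nonzero, and the kernel of the Hessian corresponds to
\(\ker(d\phi^{t(\wa)}(z)-g^j)\).
\end{lemma}

\begin{proof}
First consider \(V(\wa)\). Choose vertices \(z_k\) with
\(z_{k+1}-z_k=d_k\). The derivative in \(w_k\) vanishes exactly when
\(d_k=i\nabla f_{a_k}(w_k)\). For a variation with \(\sum\dot d_k=0\), the
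derivative in \(d\) is
\[
 \sum_k\bigl\langle w_k-\tfrac12(z_k+z_{k+1}),\,i\dot d_k\bigr\rangle .
\]
It vanishes exactly when a translation of the vertices makes
\(w_k=(z_k+z_{k+1})/2\) for all \(k\). By \eqref{eq:generating}, the two
conditions say that \(z_{k+1}=\phi^{a_k}z_k\). Linearizing them gives the
statement about the Hessian.

The space \(V_j(\wa)\) is the fixed space of an isometry of \(V(\wa^p)\) that
preserves \(A_{\wa^p}\). Hence a point of \(V_j(\wa)\) is critical for the
restriction exactly when it is critical for \(A_{\wa^p}\), and the same
holds for null vectors of the Hessian. Since \(z_k=w_k-d_k/2\), the
corresponding orbit satisfies \(z_{k+N}=g^jz_k\).
\end{proof}

Let \(L_j(\wa)\) be the lens space obtained by dividing the unit sphere of
\(V_j(\wa)\) by \(\Gamma\), and put
\[
 U_j(\wa)=\{A_\wa<0\}\subset L_j(\wa).
\]
By homogeneity, a critical point on the zero level in \(L_j(\wa)\) comes from
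a critical point in \(V_j(\wa)\), and conversely. In particular, zero is a
regular value on \(L_j(\wa)\) when \(t(\wa)\) is regular.

\subsection{Cohomology and the product}

Define the graded \(R\)-module
\[
 M_j(\wa)=H_\Gamma^*\bigl(V_j(\wa),\{A_\wa<0\}\bigr).
\]
This is equivariant cohomology with supports in the closed cone
\(\{A_\wa\ge0\}\). Forgetting supports gives a map \(\eps\) and an exact
sequence
\begin{equation}\label{eq:forget}
 \cdots\to M_j(\wa)\xrightarrow{\ \eps\ }R\to H^*(U_j(\wa))\to\cdots .
\end{equation}
The image of \(\eps\) is an ideal that is closed under the Bockstein
homomorphism. It therefore equals \(R^{\ge\iota}\) for an integer
\(\iota=\iota_j(\wa)\). If \(m=\dim_\C V_j(\wa)\), then
\(H^*(L_j(\wa))=R/R^{\ge2m}\), so \(0\le\iota\le2m\). The \emph{excess} and
the \emph{normalized index} are
\[
 b_j(\wa)=\dim\ker\eps,\qquad \delta_j(\wa)=2nN-\iota_j(\wa).
\]
By \eqref{eq:forget}, \(b_j(\wa)\) is the dimension of the cokernel of
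\(H^*(L_j(\wa))\to H^*(U_j(\wa))\). For an ellipsoid, \(A_\wa\) is a quadratic
form and \(U_j(\wa)\) is empty or retracts onto a lens subspace, so the
excess is zero.

If \(\wa\le\wa'\), enlarging supports gives a \emph{continuation map}
\(\kappa:M_j(\wa)\to M_j(\wa')\). It commutes with \(\eps\) and fits into an
exact sequence of \(R\)-modules
\begin{equation}\label{eq:triple}
 \cdots\to M_j(\wa)\xrightarrow{\ \kappa\ }M_j(\wa')
 \to H^*(U_j(\wa),U_j(\wa'))\to\cdots .
\end{equation}

Concatenation of polygons gives a linear equivariant inclusion
\[
 V_j(\wa)\oplus V_0(\wc)\subset V_j(\wa\wc).
\]
The closed polygon from \(V_0(\wc)\) is inserted after each of the \(p\)
blocks, transformed by the appropriate power of \(g^j\). The image is defined
by the vanishing of the sum of the inserted edges in one block, so its normal
representation is \(E\). On the image, \(A_{\wa\wc}=A_\wa+A_\wc\). The product
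of the two supports is therefore contained in \(\{A_{\wa\wc}\ge0\}\).

Take the cross product, apply the Thom isomorphism of the inclusion, and
enlarge supports. This defines a product of degree \(2n\),
\[
 *:M_j(\wa)\otimes M_0(\wc)\to M_j(\wa\wc).
\]
It commutes with continuation maps and with multiplication by \(u\). It is
associative, since both triple products come from the same linear inclusion
with its complex orientation. Finally,
\begin{equation}\label{eq:multiplicative}
 \eps(y*y')=e\,\eps(y)\eps(y').
\end{equation}

For a one-letter word \((s)\) with \(s\ge0\), we have \(V_0(s)=E\) and
\(A_{(s)}=f_s\ge0\). Hence \(M_0(s)=R\). Write \(\one\) for the unit of
\(M_0(0)=R\).

\begin{lemma}\label{lem:stabilization}
The map \(y\mapsto y*\one\) is an isomorphism \(M_j(\wa)\to M_j(\wa0)\).
Consequently \(b_j(\wa0)=b_j(\wa)\) and \(\delta_j(\wa0)=\delta_j(\wa)\).
\end{lemma}

\begin{proof}
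Denote the additional variables by \((w_*,d_*)\). Replacing \(d_N\) by
\(d'_N=d_N+d_*\) and deleting \((w_*,d_*)\) in every block gives a point
\(v\in V_j(\wa)\). Put \(\xi=w_*-w_N-d'_N/2\). Then \((v,\xi,d_*)\) are
equivariant linear coordinates on \(V_j(\wa0)\), and
\[
 A_{\wa0}=A_\wa(v)+\langle\xi,id_*\rangle .
\]
The subspace \(V_j(\wa)\oplus V_0(0)\) is \(\{d_*=0\}\). The cross product
with \(\one\) and the Thom map are isomorphisms. The remaining step is
induced by the inclusion of open sets
\[
 \{A_\wa(v)+\langle\xi,id_*\rangle<0\}
 \subset\{d_*\ne0\ \text{or}\ A_\wa(v)<0\}.
\]
Forgetting \(\xi\) maps both sets onto the same open set, with nonempty
convex fibers. So the inclusion is a homotopy equivalence. The last
assertion follows from \eqref{eq:multiplicative}.
\end{proof}

\subsection{Independence of the word}\label{subsec:independence}

Suppose that \(\wa\le\wa'\) and that all numbers in \([t(\wa),t(\wa')]\) are
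regular. Along the segment from \(\wa\) to \(\wa'\), the functionals increase
and zero remains a regular value on \(L_j\). Their gradients are Lipschitz,
so the usual deformation shows that \(U_j(\wa')\subset U_j(\wa)\) is a
homotopy equivalence. Thus \(\kappa\) is an isomorphism.

Now let two words have the same length and the same regular time \(t\).
Subdivide the segment between them finely, and compare each two consecutive
words with their componentwise maximum. This joins the two modules by a
\emph{chain of continuation isomorphisms}, through words whose times are as
close to \(t\) as we wish. The construction applies simultaneously to ordered
pairs of words, since maxima preserve the order.

Together with Lemma~\ref{lem:stabilization}, this shows that \(b_j(\wa)\) and
\(\delta_j(\wa)\) depend only on \(t=t(\wa)\) when \(t\) is regular. We write
\(b_j(t)\) and \(\delta_j(t)\). Both are finite and locally constant, and
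\(\delta_j\) is nondecreasing. Similarly, for \(\wa\le\wa'\) with regular
times \(t\le t'\), the number
\[
 \ell_j(t,t')=\dim\ker\kappa+\dim\coker\kappa
 =\dim H^*(U_j(\wa),U_j(\wa'))
\]
depends only on \(t\) and \(t'\). It satisfies
\(\ell_j(t,t'')\le\ell_j(t,t')+\ell_j(t',t'')\).

\section{A uniform bound for the excess}\label{sec:bound}

We first show that the classes counted by \(b_0(t)\) die within a time
independent of \(t\). We then bound the number of classes that can die in
such a time.

\subsection{The product argument}

\begin{lemma}\label{lem:annihilation}
If \(t(\wa)\) is regular and \(y\in M_0(\wa)\) satisfies \(\eps(y)=0\), then
\(u^{n+1}y=0\).
\end{lemma}

\begin{proof}
Let \(\wa\) have length \(N\) and time \(t\). Choose \(0<\eta\le\tau_0\) such
that all numbers in \((0,2\eta]\) and in \([t,t+2\eta]\) are regular.

\smallskip
\noindent\emph{Words of time \(\eta\).}
Let \(\wc\) have length \(k\) and time \(\eta\). By
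Section~\ref{subsec:independence} and Lemma~\ref{lem:stabilization}, applied
to \(M_0(\eta)=R\), the map \(\eps\) is injective on \(M_0(\wc)\) with image
\(e^{k-1}R\). Let \(\one_\wc\) be the element with
\(\eps(\one_\wc)=e^{k-1}\).

We claim that \(y'\mapsto y'*\one_\wc\) is injective on \(M_0(\wa)\). A chain
of continuation isomorphisms reduces this to \(\wc=(0,\dots,0,\eta)\); along
the chain the times of \(\wc\) and of \(\wa\wc\) both stay regular. For this
word, \(\one_\wc=\kappa(\one^{*k})\), and hence
\[
 y'*\one_\wc=\kappa(y'*\one^{*k}).
\]
This is an isomorphism by Lemma~\ref{lem:stabilization} and the choice of
\(\eta\).

\smallskip
\noindent\emph{The inverse word.}
Put \(\bar\wa=(-a_N,\dots,-a_1)\) and \(m=n(2N-1)\). The map
\((w_k,d_k)\mapsto(w_{N+1-k},-d_{N+1-k})\) carries \(A_{\bar\wa}\) to
\(-A_\wa\). Thus \(U_0(\wa)\) and \(U_0(\bar\wa)\) may be regarded as
disjoint open subsets of one lens space of dimension \(2m-1\). They carry the
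homology of that lens space in all degrees below \(\iota_0(\wa)\) and
\(\iota_0(\bar\wa)\), respectively. Nonzero homology classes of complementary
degrees in a lens space have nonzero intersection number. Therefore
\[
 \iota_0(\wa)+\iota_0(\bar\wa)\le2m .
\]
We can thus choose \(x\in M_0(\wa)\) and \(\bar x\in M_0(\bar\wa)\) with
\[
 \eps(x)=u^\alpha,\qquad \eps(\bar x)=u^\beta,\qquad \alpha+\beta\le m+1 .
\]

Set \(x'=\bar x*\one_{(\eta)}\). The word \(\wa\bar\wa\eta\) has time
\(\eta\), and \(\eps(y*x')=0\) by \eqref{eq:multiplicative}. Hence
\(y*x'=0\). The word \(\wc=\bar\wa\eta\wa\) also has time \(\eta\). Its
length is \(2N+1\), and \(\eps(x'*x)=e^2u^{\alpha+\beta}\). So \(x'*x\) is a
nonzero multiple of \(u^r\one_\wc\), where
\[
 r=\alpha+\beta+2n-2nN\le n+1 .
\]
Associativity gives \(y*(x'*x)=(y*x')*x=0\). Thus \((u^ry)*\one_\wc=0\), and
the claim above gives \(u^ry=0\).
\end{proof}

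\begin{lemma}\label{lem:lifetime}
There is \(c>0\) such that, for regular \(t\) and \(t'\) with \(t'\ge t+c\),
\[
 b_0(t)\le\ell_0(t,t'),\qquad \delta_j(t')>\delta_j(t)\quad(j\in\Z/p).
\]
\end{lemma}

\begin{proof}
Choose \(k\ge5\) with \(\tan(2\pi/k)<\lambda\). Let \(Q\) be the functional
on \(V(0^k)\) obtained by using \(\lambda|w|^2\) in place of every generating
function. Then \(A_{0^k}\le Q\le A_{\tau_0^k}\). Completing the square gives
\[
 Q=\lambda\sum_l\Bigl|w_l+\frac{id_l}{2\lambda}\Bigr|^2+B(d),\qquad
 B(d)=\Area(d)-\frac1{4\lambda}\sum_l|d_l|^2 .
\]
The Hermitian form \(B\) is defined on a space of complex dimension
\(n(k-1)\) and is diagonal in the Fourier modes. On the polygon with vertices
\(e^{il\vartheta}z\), it equals
\[
 k|z|^2\sin\frac\vartheta2
 \Bigl(\cos\frac\vartheta2-\frac1\lambda\sin\frac\vartheta2\Bigr).
\]
This is positive for \(\vartheta=2\pi/k\) and \(\vartheta=4\pi/k\). Hence the
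negative space of \(Q\) has complex dimension
\(\nu\le n(k-1)-2n\le n(k-1)-(n+1)\).

The set \(\{Q<0\}\) retracts onto the negative space with the origin removed.
So \(\eps\) is injective on \(H^*_\Gamma(V(0^k),\{Q<0\})\), with image
\(R^{\ge2\nu}\). Since \(\eps(\one^{*k})=e^{k-1}\), the image of
\(\one^{*k}\) in this module is divisible by \(u^{n+1}\). Continuing further,
we obtain \(\theta\in M_0(\tau_0^k)\) with
\[
 \kappa(\one^{*k})=u^{n+1}\theta .
\]
In particular, \(\eps(\theta)\) is a nonzero multiple of
\(u^{n(k-1)-(n+1)}\).

Put \(c=k\tau_0\), and let \(\wa\) have time \(t\). For \(y\in M_0(\wa)\)
with \(\eps(y)=0\), Lemma~\ref{lem:annihilation} gives
\[
 \kappa(y*\one^{*k})=(u^{n+1}y)*\theta=0 .
\]
Thus continuation from \(\wa0^k\) to \(\wa\tau_0^k\) kills \(\ker\eps\). For
any \(j\), multiplication by \(\theta\) and \eqref{eq:multiplicative} give
\[
 \delta_j(\wa\tau_0^k)\ge\delta_j(\wa)+2(n+1).
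\]
Append zeros to both words, and increase the appended letters of the second
word until its time is \(t'\). The first conclusion then gives
\(b_0(t)\le\dim\ker\kappa\), and the second gives
\(\delta_j(t')>\delta_j(t)\).
\end{proof}

\subsection{Critical groups}

Let \(t>0\) be nonregular. Choose \(N>t/\tau_0\) and write \(A_s\) and
\(U_j(s)\) for the objects attached to the constant word \((s/N)^N\). For
small \(\eta>0\), put
\[
 \mathcal H_j(t)=H^*\bigl(U_j(t-\eta),U_j(t+\eta)\bigr).
\]
By Lemma~\ref{lem:critical}, the critical set of \(A_t\) on its zero level in
\(L_j\) is a finite union of circles. There is one circle for each
\(\Gamma\)-orbit of closed characteristics on which \(\phi^t=g^j\). For
\(j\ne0\), every such closed characteristic is itself \(\Gamma\)-invariant.

\begin{lemma}\label{lem:local}
The group \(\mathcal H_j(t)\) is a direct sum of graded critical groups, one
for each of these circles, and the following hold.
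\begin{itemize}
 \item[\textup{(i)}] \(\delta_j(t+\eta)-\delta_j(t-\eta)\le2\).
 \item[\textup{(ii)}] The Euler characteristic of \(\mathcal H_j(t)\) is zero.
 \item[\textup{(iii)}] \(\dim\mathcal H_0(t)\) is bounded independently of
 \(t\).
 \item[\textup{(iv)}] Let \(\gamma\) be a symmetry with
 \(\gamma g\gamma^{-1}=g^a\). Put \(j'=aj\) if \(\gamma\) is unitary, and
 \(j'=-aj\) otherwise. The critical group of a closed characteristic \(x\) in
 \(\mathcal H_j(t)\) is isomorphic, as a graded space, to that of
 \(\gamma x\) in \(\mathcal H_{j'}(t)\).
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:generating}, \(\partial_sA_s\ge0\), with equality only where all
\(w_k\) vanish. This locus misses the critical circles. Choose a smooth
function \(\chi\ge0\) on \(L_j\) that is positive on the locus and vanishes
near the circles. For \(s\) close to \(t\) and \(0\le r\le1\), every critical
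point of \(A_s+r(s-t)\chi\) on its zero level lies near the circles, where
the function equals \(A_s\). Hence there are none for \(s\ne t\), and we may
replace \(A_s\) by \(A_s+(s-t)\chi\) in computing \(\mathcal H_j(t)\).

The new family has positive derivative in \(s\). Solving for the value of
\(s\) at which it vanishes defines a function \(\Theta\), with Lipschitz
gradient, on a neighborhood of the zero level. Then \(\mathcal H_j(t)\) is the
relative cohomology of the sublevel sets of \(-\Theta\) across its only
critical value \(-t\). It therefore splits into the critical groups of the
circles; see~\cite{GM,Chang}. Near the circles, \(\Theta\) is \(C^3\) and is
defined by \(A_{\Theta(v)}(v)=0\). Along them its Hessian is a nonzero
multiple of that of \(A_t\).

(i) Each critical group is computed in a neighborhood that retracts onto a
circle, and \(u\) vanishes on such a neighborhood. So \(u\) annihilates
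\(\mathcal H_j(t)\). By \eqref{eq:triple}, \(u\) times any class at time
\(t+\eta\) comes from time \(t-\eta\). Applying \(\eps\) proves the
inequality.

(ii) Approximate \(H\) in \(C^2\) on the unit sphere by a smooth
\(\Gamma\)-invariant homogeneous Hamiltonian whose closed orbits on the
quotient by \(\Gamma\) are nondegenerate. This does not change the pair
\((U_j(t-\eta),U_j(t+\eta))\) up to isotopy. The decomposition above applies
at each of the finitely many nonregular values of the new Hamiltonian in
\((t-\eta,t+\eta)\). By Lemma~\ref{lem:critical}, all its critical circles
are Morse--Bott nondegenerate. Each contributes zero to the Euler
characteristic.

(iii) We use the iteration argument of Gromoll and Meyer~\cite{GM}. The
dimension in question is \(\ell_0(t-\eta,t+\eta)\), so we are free to choose
\(N\). Divide the finitely many least periods into classes with rational
ratios. For each class, fix \(\tau_*<\tau_0\) such that every period in the
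class is an integer multiple of \(\tau_*\). All closed characteristics that
contribute at \(t\) belong to one class. Take \(N=t/\tau_*\).

Let \(x\) have least period \(T\), with \(t=mT\), and let \(P=d\phi^T\) at a
point of \(x\). Let \(q\) be the least common multiple of the orders of the
roots of unity in the spectrum of \(P\), and put \(d=\gcd(m,q)\). Then
\(\ker(P^m-I)=\ker(P^d-I)\).

The cyclic shift by \(dT/\tau_*\) places acts on \(L_0\) and preserves
\(\Theta\) near the circle of \(x\). Near that circle, its fixed manifold is
the lens space for words of length \(dT/\tau_*\). On this manifold,
\(\Theta\) is \(m/d\) times the corresponding function for the period \(dT\).
By Lemma~\ref{lem:critical}, the kernel of the Hessian is tangent to the
fixed manifold. The Hessian is therefore nondegenerate on the normal bundle.

The Morse lemma with parameters and the Thom isomorphism now identify the
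critical group, up to a degree shift, with the critical group of \(x\) at the
period \(dT\). The latter has coefficients twisted by the orientation of the
negative normal bundle. There are finitely many pairs \((x,d)\), and two
possible twists over a circle. Each of the resulting groups is
finite-dimensional. This proves the bound.

(iv) A unitary \(\gamma\) acts componentwise. An antiunitary \(\gamma\) acts
by \((w_k,d_k)\mapsto(\gamma w_{-k},-\gamma d_{-k})\), with indices modulo
\(pN\). In either case we obtain an isometry \(V_j\to V_{j'}\) that preserves
every \(A_s\) and normalizes the action of \(\Gamma\). It descends to the
lens spaces, carries the circle of \(x\) to that of \(\gamma x\), and
identifies the germs of \(\Theta\).
\end{proof}

\begin{corollary}\label{cor:bounded}
The function \(b_0\) is bounded on the positive regular numbers.
\end{corollary}

\begin{proof}
Choose a regular \(t'\in[t+c,t+c+1]\). By Lemma~\ref{lem:lifetime} and
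subadditivity,
\[
 b_0(t)\le\ell_0(t,t')\le\sum_{s}\dim\mathcal H_0(s),
\]
where \(s\) runs over the periods in \((t,t')\). Their number is bounded
independently of \(t\), because there are finitely many closed
characteristics. Apply Lemma~\ref{lem:local}(iii).
\end{proof}

\section{A Smith inequality}\label{sec:smith}

We use the following form of Smith theory~\cite[Chapter~III]{Bre}. If
\(\Z/p\) acts smoothly on a manifold whose mod \(p\) cohomology has finite
total dimension, then the total dimension for the fixed set is no larger.

\begin{lemma}\label{lem:smith}
If \(t\) and \(pt\) are regular, then
\begin{equation}\label{eq:smith}
 b_0(pt)-\sum_{j\in\Z/p}b_j(t)
 \ \ge\ \Bigl|\delta_0(pt)-\sum_{j\in\Z/p}\delta_j(t)\Bigr| .
\end{equation}
\end{lemma}

\begin{proof}
Consider any word of regular time and any \(j\). Write \(L\), \(U\),
\(\iota\), and \(b\) for the associated objects. Let \(\dim L=2m-1\), and let
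\(U^+\subset L\) be the set where the functional is positive. The restriction
\(H^*(L)\to H^*(U)\) has rank \(\iota\) and a cokernel of dimension \(b\).
Since zero is a regular value, Lefschetz duality gives
\(\dim H^*(U^+)=\dim H^*(L,U)\). Hence
\begin{equation}\label{eq:two-counts}
 \dim H^*(U)=\iota+b,\qquad \dim H^*(U^+)=2m-\iota+b .
\end{equation}

Now let \(\wa\) have length \(N\) and time \(t\). The cyclic shift by \(N\)
places generates an action of \(\Z/p\) on \(L_0(\wa^p)\) that preserves the
functional. A point of this lens space is fixed exactly when the shift acts
on a representative as a power of \(g\). That power is unique, because
\(\Gamma\) acts freely. The fixed set is thus the disjoint union of the lens
spaces \(L_j(\wa)\), \(j\in\Z/p\).

Apply Smith theory to \(U\) and to \(U^+\) in \(L_0(\wa^p)\). By
\eqref{eq:dimensions}, \(\dim V_0(\wa^p)=\sum_j\dim V_j(\wa)\), so the terms
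\(2m\) in \eqref{eq:two-counts} cancel. For both choices of sign we obtain
\[
 \pm\iota_0(\wa^p)+b_0(pt)\ge\sum_j\bigl(\pm\iota_j(\wa)+b_j(t)\bigr).
\]
Finally,
\(\iota_0(\wa^p)-\sum_j\iota_j(\wa)=\sum_j\delta_j(t)-\delta_0(pt)\).
\end{proof}

Call \(t>0\) \emph{generic} if \(p^kt\) is regular for every \(k\in\Z\). Only
countably many positive numbers are not generic.

\begin{lemma}\label{lem:window}
There are arbitrarily long intervals in \((0,\infty)\) on which every generic
\(t\) satisfies
\begin{equation}\label{eq:equality}
 b_j(t)=0\quad(j\ne0),\qquad \delta_0(pt)=\sum_{j\in\Z/p}\delta_j(t).
\end{equation}
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:bounded}, the integer-valued function \(b_0\) attains
its maximum \(K\) on an interval \(I\) of positive regular numbers. By
\eqref{eq:smith}, \(b_0(pt)\ge b_0(t)\) for generic \(t\). Hence
\(b_0(t)=b_0(pt)=K\) for every generic \(t\in p^kI\) and every \(k\ge0\). For
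these \(t\), the left side of \eqref{eq:smith} is \(-\sum_{j\ne0}b_j(t)\),
while the right side is nonnegative. Both sides must vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:excess}]
The number \(K\) is finite by Corollary~\ref{cor:bounded}. For generic \(t\),
summing \eqref{eq:smith} along the sequence \(p^kt\) gives
\[
 \sum_{k\ge0}\sum_{j\ne0}b_j(p^kt)\le K .
\]
Integration over \([1,p]\) with respect to \(dt/t\) proves the integral
bound. The last assertion follows from Lemma~\ref{lem:window}, since \(b_j\)
is locally constant on the regular numbers.
\end{proof}

\section{The symmetry criterion}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(g\) generate the given normal subgroup, and let \(p\) be its order. An
antiunitary map has even order, and an antiunitary involution has fixed
vectors. So \(g\) is unitary. It has no eigenvalue one, and the preceding
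sections apply.

Take an interval from Lemma~\ref{lem:window} of length greater than \(c\). By
Lemma~\ref{lem:lifetime}, \(\delta_1\) jumps at some nonregular point \(t\)
in its interior. Choose generic numbers \(t_-<t<t_+\) very close to \(t\),
and put
\[
 J_j=\delta_j(t_+)-\delta_j(t_-)\ge0 .
\]
Then \(J_1>0\). We may assume that \([pt_-,pt_+]\) contains no nonregular
number other than possibly \(pt\). Equation~\eqref{eq:equality} and
Lemma~\ref{lem:local}(i) give
\begin{equation}\label{eq:jumps}
 \sum_{j\in\Z/p}J_j=\delta_0(pt_+)-\delta_0(pt_-)\le2 .
\end{equation}

Let \(j\ne0\). By \eqref{eq:equality}, \(\eps\) is injective at both times
\(t_\pm\). The continuation map is therefore the inclusion of one ideal
\(R^{\ge\iota}\) into another. By \eqref{eq:triple}, \(\mathcal H_j(t)\) is
one-dimensional in each of \(J_j\) consecutive degrees and vanishes in all
other degrees. Its Euler characteristic is zero by
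Lemma~\ref{lem:local}(ii), so \(J_j\) is even. Now \eqref{eq:jumps} forces
\(J_1=2\) and \(J_j=0\) for \(j\ne1\). In particular,
\(\mathcal H_j(t)=0\) for \(j\ne0,1\).

Choose a closed characteristic \(x\) with a nonzero critical group in
\(\mathcal H_1(t)\), and let \(\gamma\in G\). Since \(\gamma\) normalizes
\(\Gamma\), Lemma~\ref{lem:local}(iv) shows that \(\gamma x\) has an
isomorphic graded critical group in \(\mathcal H_{j'}(t)\) for some
\(j'\ne0\). Hence \(j'=1\). If \(\gamma x\ne x\), these two closed
characteristics give different summands of \(\mathcal H_1(t)\). Some degree
of \(\mathcal H_1(t)\) would then have dimension at least two, which is
impossible. Thus \(\gamma x=x\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:line}]
We first check that a group preserving a closed characteristic preserves a
complex line. Write the corresponding orbit as
\[
 x(t)=\sum_{m\in\Z}x_m\,e^{2\pi imt/T},\qquad x_m\in\C^n .
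\]
For a unitary element \(\gamma\), we have \(\gamma x(t)=x(s+t)\) for some
\(s\). For an antiunitary element, \(\gamma x(t)=x(s-t)\). In both cases,
comparison of Fourier coefficients gives \(\gamma x_m\in\C x_m\). Any nonzero
\(x_m\) spans an invariant line. It therefore suffices to verify the
hypothesis of Theorem~\ref{thm:main}.

In case (a), adjoin \(-I\) to \(G\) and use the central subgroup
\(\{\pm I\}\). In case (b), a central element of prime order is a nontrivial
scalar by Schur's lemma.

In case (c), let \(G_+\) be the subgroup of unitary elements. Among the
normal subgroups of \(G\) that lie in \(G_+\) and have a nonzero fixed
vector, choose a maximal one \(G_0\). The complex subspace \(F=\Fix(G_0)\) is
\(G\)-invariant. If \(G_0=G_+\), then \(G\) acts on \(F\) trivially or through
an antiunitary involution. It would then preserve a complex line. So
\(G_0\ne G_+\).

Since \(G\) is supersolvable, \(G_+/G_0\) contains a subgroup of prime order
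that is normal in \(G/G_0\). By maximality of \(G_0\), this subgroup has no
nonzero fixed vector in \(F\), and hence acts freely on \(\Sigma\cap F\).
The gradient of \(H\) is tangent to \(F\) along \(F\). Thus the closed
characteristics of the star-shaped hypersurface \(\Sigma\cap F\subset F\) are
closed characteristics of \(\Sigma\). We have \(\dim_\C F\ge2\), and
Theorem~\ref{thm:main} applies to \(\Sigma\cap F\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mechanical}]
The energy \(\frac12|\dot q|^2+W(q)\) is proper and has positive radial
derivative away from the origin. Its levels above \(W(0)\) are therefore
compact, strictly star-shaped, and centrally symmetric. Identify phase space
with \(\C^n\). The orthogonal maps preserving \(W\) act unitarily, and time
reversal acts by complex conjugation. A complex line invariant under all of
these is the complexification of an invariant real line. There is none, so
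Corollary~\ref{cor:line}(a) applies.
\end{proof}

\begin{example}\label{ex:examples}
Put \(\zeta=e^{2\pi i/n}\). The maps
\[
 (z_1,\dots,z_n)\mapsto(z_n,z_1,\dots,z_{n-1}),\qquad
 (z_1,\dots,z_n)\mapsto(\zeta z_1,\zeta^2z_2,\dots,\zeta^nz_n)
\]
generate a finite irreducible group that contains the scalar \(\zeta\). By
Corollary~\ref{cor:line}(b), every compact strictly star-shaped \(C^3\)
hypersurface invariant under these two maps carries infinitely many closed
characteristics. When \(n\) is prime, each nonscalar element has \(n\)
distinct eigenvalues. For odd prime \(n\), the result thus cannot be obtained
by restricting to a four-dimensional fixed subspace.

In the other direction, an ellipsoid \(\sum|z_k|^2/a_k=1\) with pairwise
irrational ratios \(a_k/a_l\) has exactly \(n\) closed characteristics. It is
invariant under all diagonal unitary maps and under complex conjugation, and
these maps preserve every coordinate line.
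\end{example}

\begin{remark}
The Smith inequality gains the terms \(b_j(t)\), \(j\ne0\), from the
nontrivial homotopy classes of the quotient. It has no such gain for a
hypersurface without symmetry. If \(G=\Gamma\), Theorem~\ref{thm:excess}
still holds, but we have not derived a lower bound of \(n\) from it. In
particular, the argument does not remove the nondegeneracy and mean index
hypotheses of~\cite{FZ} for general star-shaped hypersurfaces.
\end{remark}

\begin{thebibliography}{99}

\bibitem{All}
S. Allais, \emph{On the Hofer--Zehnder conjecture on \(\C P^d\) via
generating functions}, with an appendix by E. Shelukhin,
Internat. J. Math. \textbf{33} (2022).

\bibitem{Bre}
G. E. Bredon, \emph{Introduction to compact transformation groups},
Academic Press, 1972.

\bibitem{Chang}
K.-C. Chang, \emph{Infinite dimensional Morse theory and multiple solution
problems}, Birkh\"auser, 1993.

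\bibitem{CGG1}
E. \c{C}ineli, V. L. Ginzburg, and B. Z. G\"urel, \emph{Closed orbits of
dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures},
arXiv:2410.13093.

\bibitem{CGG2}
E. \c{C}ineli, V. L. Ginzburg, and B. Z. G\"urel, \emph{Filtered symplectic
homology and closed Reeb orbits}, arXiv:2606.13372.

\bibitem{CGG3}
E. \c{C}ineli, V. L. Ginzburg, and B. Z. G\"urel, \emph{On the Hofer--Zehnder
conjecture for Reeb flows without symmetry}, arXiv:2611.17542.

\bibitem{CGHHL1}
D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, and H. Liu,
\emph{Contact three-manifolds with exactly two simple Reeb orbits},
Geom. Topol. \textbf{27} (2023).

\bibitem{CGHHL2}
D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, and H. Liu,
\emph{Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture},
arXiv:2310.07636.

\bibitem{DLLW}
H. Duan, H. Liu, Y. Long, and W. Wang, \emph{Generalized common index jump
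theorem with applications to closed characteristics on star-shaped
hypersurfaces and beyond}, J. Funct. Anal. \textbf{286} (2024).

\bibitem{FZ}
Z. Fan and Z. Zhao, \emph{A mean index criterion for multiple closed
characteristics}, arXiv preprint, November 2026.

\bibitem{Giv}
A. B. Givental, \emph{Nonlinear generalization of the Maslov index},
Theory of singularities and its applications, Adv. Soviet Math. \textbf{1},
Amer. Math. Soc., 1990, 71--103.

\bibitem{GKPS}
G. Granja, Y. Karshon, M. Pabiniak, and S. Sandon, \emph{Givental's
non-linear Maslov index on lens spaces}, Int. Math. Res. Not. (2021).

\bibitem{GM}
D. Gromoll and W. Meyer, \emph{Periodic geodesics on compact Riemannian
manifolds}, J. Differential Geom. \textbf{3} (1969), 493--510.

\bibitem{KS}
A. Kislev and E. Shelukhin, \emph{Bounds on spectral norms and barcodes},
Geom. Topol. \textbf{25} (2021), 3257--3350.

\bibitem{LLZ}
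C. Liu, Y. Long, and C. Zhu, \emph{Multiplicity of closed characteristics on
symmetric convex hypersurfaces in \(\R^{2n}\)}, Math. Ann. \textbf{323}
(2002), 201--215.

\bibitem{LZ}
Y. Long and C. Zhu, \emph{Closed characteristics on compact convex
hypersurfaces in \(\R^{2n}\)}, Ann. of Math. (2) \textbf{155} (2002),
317--368.

\bibitem{OAI}
OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian
sphere}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Rab}
P. H. Rabinowitz, \emph{Periodic solutions of Hamiltonian systems},
Comm. Pure Appl. Math. \textbf{31} (1978), 157--184.

\bibitem{She}
E. Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. (2)
\textbf{195} (2022), 775--839.

\bibitem{The}
D. Th\'eret, \emph{Rotation numbers of Hamiltonian isotopies in complex
projective spaces}, Duke Math. J. \textbf{94} (1998), 13--27.

\end{thebibliography}

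\end{document}
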